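\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{conv}[thrm]{Convention}
\def\eps{\varepsilon}
\def\CP{\mathbb{CP}}
\def\cX{\mathcal X}
\def\cD{\mathcal D}

\begin{document}

\begin{center}
{\Large \bf Hermitian metrics of positive Ricci curvature\\[5pt] on rational surfaces and toric manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
It is shown that a compact complex surface carries a Hermitian metric of positive Riemannian Ricci curvature if and only if it is rational. In any dimension, such a metric exists on every projective toric manifold, where it can be chosen torus invariant, and on every iterated blow-up of such a manifold at points. The metrics come from K\"ahler metrics on Fano orbifolds, whose cone angles can be opened to $2\pi$ with positive Ricci curvature once torsion is allowed.

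\medskip

Keywords: Hermitian metric, positive Ricci curvature, rational surface, toric manifold, Fano orbifold

\medskip

AMS MSC2020: 53C55, 53C21, 14J26, 14M25
\end{abstract}

\tableofcontents

\section{Introduction}
A recurring problem in non-K\"ahler geometry is to decide how much of the link between curvature and complex structure survives when the fundamental form is no longer closed. For positive Ricci curvature the K\"ahler picture is complete. By Yau's theorem \cite{Yau}, a compact complex manifold has a K\"ahler metric with $Ric>0$ exactly when it is Fano. In complex dimension two this leaves the del Pezzo surfaces, which form ten deformation types.

Two neighbouring conditions on a compact Hermitian surface have been studied in depth. A Hermitian Einstein metric of positive scalar curvature need not be K\"ahler, but it exists precisely on the del Pezzo surfaces \cite{Tian,Le,CLW}. Positive scalar curvature alone forces all plurigenera to vanish, by the work of Gauduchon \cite{G1,G2} (see also \cite{Yang}). Combined with Myers' theorem, this shows that a compact Hermitian surface with $Ric>0$ is rational. The question is where, between the del Pezzo surfaces and all rational surfaces, the answer lies. The Hirzebruch surfaces are easy examples, obtained by shrinking the fibres \cite{Nash}. The difficulty is to blow up many points, or infinitely near points. A parallel question, for almost K\"ahler metrics with $Ric\ge0$ on $\CP^2\#k\overline{\CP}{}^2$, $k\ge 9$, is raised in \cite{NNP}.

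More is known if the complex structure is forgotten. The smooth manifolds underlying rational surfaces carry metrics with $Ric>0$ by Sha and Yang \cite{SY} (see also Perelman \cite{Per}). Bazaikin and Matvienko \cite{BM} found invariant ones on all closed simply connected 4-manifolds with an effective $T^2$-action, and torus actions of cohomogeneity two in higher dimensions are treated in \cite{CG}. These constructions are not concerned with a compatible complex structure. For toric manifolds of complex dimension at least three, positive Ricci curvature is known in special cases: Fano manifolds, iterated projective bundles \cite{Nash}, and manifolds reached by connected sum and surgery techniques \cite{Bur,Rei}. We know of no earlier result covering all projective toric manifolds, even for metrics that are neither invariant nor Hermitian.

Our first result settles the question for surfaces.

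\begin{thrm}\label{main}
A compact complex surface admits a Hermitian metric of positive Ricci curvature if and only if it is rational.
\end{thrm}

The same arguments give

\begin{cor}\label{nonneg}
A compact complex surface with finite fundamental group admits a Hermitian metric of non-negative Ricci curvature if and only if it is a rational, a K3 or an Enriques surface.
\end{cor}

The existence part of Theorem~\ref{main} is a special case of a result valid in all dimensions.

\begin{thrm}\label{toric}
Let $X$ be a projective toric manifold of complex dimension $n\ge 2$.

a) $X$ admits a $T^n$-invariant Hermitian metric of positive Ricci curvature.

b) Every manifold obtained from $X$ by a finite sequence of blow-ups at points, possibly infinitely near, admits a Hermitian metric of positive Ricci curvature.
\end{thrm}

In particular, by Delzant's theorem \cite{Del}, every closed symplectic toric manifold has an invariant Riemannian metric with $Ric>0$. Both theorems rest on the following criterion, which requires no symmetry.

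\begin{thrm}\label{log}
Let $X$ be a projective manifold and $D_1+\dots+D_l$ a simple normal crossing divisor. Suppose that
\[
-K_X-\sum_{i=1}^l\Big(1-\frac1{m_i}\Big)D_i
\]
is ample for some integers $m_i\ge4$.

Then $X$ admits a Hermitian metric of positive Ricci curvature. It can be chosen K\"ahler outside any given neighbourhood of $\bigcup D_i$, and invariant under any given compact group of biholomorphisms preserving each $D_i$.
\end{thrm}

\begin{cor}\label{lcy}
Let $D_1+\dots+D_l$ be a simple normal crossing divisor on a projective manifold $X$. If $-K_X-\sum D_i$ is nef and $\sum a_iD_i$ is ample for some positive integers $a_i$, then the conclusions of Theorem~\ref{log} hold.
\end{cor}

The hypothesis of Theorem~\ref{log} provides a K\"ahler orbifold metric with $Ric>0$ and cone angle $2\pi/m_i$ along $D_i$. Fano orbifolds are a familiar source of positive Ricci curvature in Sasakian geometry \cite{BGN}, and it is known that every projective toric manifold underlies one (see e.g.\ \cite{Leg}). Rounding off a cone by a concave warping function is also a standard device. When the divisor is pluri-anticanonical, K\"ahler--Einstein cone metrics can be smoothed through K\"ahler metrics with $Ric>0$ \cite{CDS}, but no such smoothing exists unless $X$ is Fano.

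The new point is to open the angle while leaving the metric in the directions tangent to the divisor unchanged, as a function of the radius. This destroys the closedness of the fundamental form (Remark~\ref{tors}). However, the metric stays Hermitian, and the loss in Ricci curvature can be made arbitrarily small.

\begin{conv}
Manifolds are connected. A Hermitian metric is a Riemannian metric invariant under the complex structure, and $Ric$ always denotes the Ricci tensor of its Levi-Civita connection. For a complex 1-form $\zeta=\zeta_1+i\zeta_2$ we put $|\zeta|^2=\zeta_1\otimes\zeta_1+\zeta_2\otimes\zeta_2$; this tensor is Hermitian when $\zeta$ has type $(1,0)$. Tensors on an orbifold are understood in uniformizing charts.
\end{conv}

\section{Preliminaries}
We collect here the curvature formulas and the existence theorem for K\"ahler orbifolds that will be used below.

\subsection{Circle invariant metrics and their Ricci curvature}
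Let $\vartheta$ be a connection form on a principal circle bundle over a Riemannian manifold $(B,\check g)$, and let $\varphi$ be a positive function on $B$. Consider
\[
g=\check g+\varphi^2\vartheta^2,\qquad \Omega=\varphi\, d\vartheta .
\]
Denote by $e$ the unit vertical vector with $\vartheta(e)>0$, and identify $Y\in TB$ with its horizontal lift. The well-known Kaluza--Klein formulas (cf.\ \cite[Chapter~9]{Bes}) read
\begin{equation}\label{kk}
\begin{split}
Ric(Y,Y)&=Ric_{\check g}(Y,Y)-\varphi^{-1}\check\nabla^2\varphi(Y,Y)-\tfrac12\|Y\lrcorner\,\Omega\|^2,\\
Ric(e,e)&=-\varphi^{-1}\operatorname{tr}\check\nabla^2\varphi+\tfrac12\|\Omega\|^2,\\
Ric(e,Y)&=\tfrac12(d^*\Omega)(Y)-\Omega(\check\nabla\log\varphi,Y),
\end{split}
\end{equation}
where the norms and the operators on the right are those of $\check g$.

\subsection{Orbifold structures along a normal crossing divisor}
Let $\sum D_i$ be a simple normal crossing divisor on a compact complex manifold $X$, and put $\Delta=\sum(1-1/m_i)D_i$ with integers $m_i\ge2$. Near any point there are coordinates $w_1,\dots,w_n$ in which the components of the divisor are coordinate hyperplanes. Substituting $w_j=z_j^{m_i}$ whenever $D_i=\{w_j=0\}$ gives the charts of a complex orbifold $\cX=(X,\Delta)$. Its local groups are products of cyclic groups, each rotating one coordinate, and $c_1(\cX)=-c_1(K_X+\Delta)$.

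We need the orbifold form of Yau's theorem.

\begin{thrm}[\cite{Yau,Fau}]\label{cy}
On a compact effective K\"ahler orbifold, each closed real $(1,1)$-form representing $2\pi c_1$ is the Ricci form of a unique K\"ahler metric in any given K\"ahler class.
\end{thrm}

\begin{lemma}\label{fano}
If $-(K_X+\Delta)$ is ample, then $\cX$ has a K\"ahler metric with $Ric>0$. It can be chosen invariant under a given compact group of biholomorphisms of $X$ preserving each $D_i$.
\end{lemma}
\begin{proof}
Take an invariant K\"ahler form $\omega_0$ on $X$ in the class $-2\pi c_1(K_X+\Delta)$. Take defining sections $s_i$ of $D_i$ and Hermitian bundle metrics for which the functions $|s_i|$ are invariant. The function $\sigma=\sum|s_i|^{2/m_i}$ is smooth on $\cX$.

In a chart, $\omega_0$ is non-negative. Its kernel at a point is spanned by the vectors $\partial/\partial z_j$ corresponding to the components through that point, and $i\partial\bar\partial\sigma$ is positive definite on this kernel. By compactness, $\omega=\omega_0+t\,i\partial\bar\partial\sigma$ is an orbifold K\"ahler form for small $t>0$. Theorem~\ref{cy} gives a K\"ahler metric in $[\omega]$ with Ricci form $\omega$, and it is invariant by uniqueness.
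\end{proof}

\section{Hermitian metrics near an orbifold divisor}\label{near}
Let $g$ be a Hermitian metric on $\cX=(X,\Delta)$, not necessarily K\"ahler. Fix a component $D$ of $\Delta$ of order $m\ge4$, and let
\[
\cX'=\big(X,\Delta-(1-1/m)D\big)
\]
be the orbifold obtained by forgetting this component. Near $D$ it has charts $(w,y)\in\mathbb C\times\mathbb C^{n-1}$ with $D=\{w=0\}$ and local groups acting on $y$ only. The corresponding charts of $\cX$ are $(z,y)$, with $w=z^m$.

The coordinates $y$ make $D$ a compact orbifold $\cD$. Let $N\to\cD$ be its holomorphic normal line bundle in $\cX'$, and let $J_0$ be the complex structure of the total space. We also write $(w,y)$ for the induced coordinates on $N$, linear on the fibres, and again put $w=z^m$. Tensors on $\cD$ are pulled back to $N$ without change of notation. All estimates refer to a fixed finite family of relatively compact charts.

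Choose an auxiliary Hermitian metric on $\cX'$. Its normal exponential map $\Psi$ identifies a neighbourhood of the zero section of $N$ with a neighbourhood of $\cD$ in $\cX'$. It is smooth, and
\begin{equation}\label{psi}
\Psi(w,y)=\big(w+O(|w|^2),\ y+w\,\xi(y)+O(|w|^2)\big)
\end{equation}
for a smooth $\mathbb C^{n-1}$-valued function $\xi$. Let $J$ be the pull-back by $\Psi$ of the complex structure of $\cX'$.

\begin{lemma}\label{cs}
The smooth tensor $E=J-J_0$ vanishes on the zero section. Moreover, $dw(EY)=O(|w|^2)$ for every real coordinate vector field $Y$ in the $y$-directions.
\end{lemma}
\begin{proof}
The differential of \eqref{psi} is complex linear at $w=0$, which gives the first claim. The function $w\circ\Psi=w+\psi$, where $\psi=O(|w|^2)$, is $J$-holomorphic. Hence $dw\circ E=i\,d\psi-d\psi\circ J$. Now $d\psi(Y)$ and $d\psi(J_0Y)$ are $O(|w|^2)$, while both $d\psi$ and $EY$ are $O(|w|)$.
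\end{proof}

We write $O_k$ for a tensor on $\{z\ne0\}$ whose components in the coordinates $(z,y)$ have derivatives of order $j$ bounded by $C_j|z|^{k-j}$, for all $j\ge0$. This class is preserved by the coordinate changes of $N$.

Given a Hermitian norm on $N$, we denote by $x$ the length of a vector, as a function on $N$. Off the zero section,
\[
\partial\log x^2=d\log x+i\Theta,
\]
where $\partial$ refers to $J_0$ and $\Theta$ is a connection form on the unit circle bundle $S\to\cD$.

\begin{lemma}\label{nf}
There are a Hermitian norm on $N$ and, on $\cD$, a Hermitian metric $g_D$, a real function $p$, a $(1,0)$-form $\tau$ and a Hermitian symmetric tensor $b$, all uniquely determined, such that $\Psi^*g=g_0+O_3$, where
\begin{equation}\label{g0}
g_0=(1+p\rho^2)\Big|\frac{\rho}{m}\,\partial\log x^2+\rho\,\tau\Big|^2+g_D+\rho^2b,\qquad \rho=x^{1/m}.
\end{equation}
\end{lemma}
\begin{proof}
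By \eqref{psi}, in the coordinates $(z,y)$ the map $\Psi$ is the identity plus $O_m$. So the components of $\Psi^*g$ differ from those of $g$ by $O_{m-1}$, hence by $O_3$.

Expand the components of $g$ in $z,\bar z$, and use the invariance under $z\mapsto e^{2\pi i/m}z$. A monomial $z^j\bar z^k$ can occur in the coefficient of $dz\,d\bar z$ or of $dy^\mu d\bar y^\nu$ only if $j\equiv k$, and in that of $dz\,d\bar y^\nu$ only if $j+1\equiv k$, modulo $m$. Since $m\ge4$, the only such monomials of degree at most two are $1,|z|^2$ in the first case and $\bar z$ in the second. Completing the square, we get
\[
\Psi^*g=(1+ph|z|^2)\,h\,|dz+zA|^2+g_D+h|z|^2b+O_3
\]
with uniquely determined $h>0$, $p$, $g_D$, $b$ and a $(1,0)$-form $A$, all depending on $y$ only.

The function $h$ is the squared length of $\partial/\partial(\operatorname{Re}z)$ along $D$, so $x^2=h^m|w|^2$ defines a Hermitian norm on $N$. We have $\rho^2=h|z|^2$ and $\frac1m\partial\log x^2=dz/z+\partial\log h$. Thus \eqref{g0} holds with $\tau=A-\partial\log h$. The form of \eqref{g0} does not depend on the chart, so by uniqueness $p,\tau,g_D,b$ are globally defined.
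\end{proof}

\section{Opening the cone angle}
The aim of this section is the next result, from which all the theorems will follow. We keep the notation of Section~\ref{near}.

\begin{thrm}\label{open}
Let $g$ be a Hermitian metric with $Ric>0$ on $\cX$, and let $D$ be a component of $\Delta$ of order $m\ge4$.

Then $\cX'$ has a Hermitian metric with $Ric>0$ which equals $g$ outside any given neighbourhood of $D$. If $g$ is invariant under a compact group of biholomorphisms preserving each component of $\Delta$, the new metric can be chosen invariant as well.
\end{thrm}

\subsection{The model metrics}
Let $a>0$ be such that $\delta=2a\log m\le\frac14$; its value will be fixed later. Put
\[
f_0(r)=\frac rm,\qquad f_\eps(r)=\frac rm\; m^{(1+r^2/\eps^2)^{-a}}\quad(\eps>0).
\]
The surface $dr^2+f_\eps^2d\theta^2$ is smooth at the origin and asymptotic to the cone of angle $2\pi/m$. For $f=f_\eps$ we set
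\[
u=1-\frac{rf'}{f},\qquad K=-\frac{f''}{f}.
\]
Both vanish when $\eps=0$. For $\eps>0$ and $q=r^2/\eps^2$, differentiation gives
\[
u=\frac{\delta q}{(1+q)^{1+a}},\qquad ru'=2u\,\frac{1-aq}{1+q},\qquad r^2K=ru'+u(1-u).
\]
In particular $-2au\le ru'\le 2u$. Since $2a\le\delta\le\frac14$, we obtain for all $\eps\ge0$
\begin{equation}\label{prof}
\frac rm\le f\le r,\qquad 0<f'\le1,\qquad 0\le u\le\delta,\qquad |u'|\le\frac{2u}{r},\qquad K\ge\frac{u}{2r^2}.
\end{equation}

Define the radius $r=r_\eps(x)$ by
\begin{equation}\label{rad}
\log x=m\log r+\int_r^\infty\Big(\frac ms-\frac1{f_\eps(s)}\Big)ds .
\end{equation}
The integrand is non-negative and is $O(s^{-1-2a})$ at infinity. The right-hand side has derivative $1/f_\eps(r)\ge1/r$. Therefore $r_\eps$ is a diffeomorphism of $(0,\infty)$, and
\begin{equation}\label{dr}
dr=f_\eps(r)\,d\log x,\qquad r_\eps(x)\le r_0(x)=\rho .
\end{equation}
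For $\lambda>0$ we have the scaling relations
\begin{equation}\label{scal}
f_\eps(\lambda r)=\lambda f_{\eps/\lambda}(r),\qquad r_\eps(\lambda^mx)=\lambda\, r_{\eps/\lambda}(x).
\end{equation}
As $\eps\to0$, the integral in \eqref{rad} tends to zero and $f_\eps\to f_0$ in $C^\infty_{loc}(0,\infty)$. Hence $r_\eps\to r_0$ in $C^\infty_{loc}(0,\infty)$.

With $r=r_\eps(x)$, $f=f_\eps(r)$ and $P=\sqrt{1+pr^2}$ we now define
\begin{equation}\label{ge}
g_\eps=P^2\big|f\,\partial\log x^2+r\tau\big|^2+g_D+r^2b .
\end{equation}
For $\eps=0$ this is \eqref{g0}. By \eqref{dr}, these are $J_0$-Hermitian metrics on a punctured neighbourhood of the zero section which does not depend on $a$ or $\eps$. There $g_\eps\to g_0$ in $C^\infty_{loc}$ as $\eps\to0$.

\begin{lemma}\label{smooth}
For $\eps>0$, $g_\eps$ extends across the zero section to a smooth $J_0$-Hermitian metric.
\end{lemma}
\begin{proof}
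The quotient $f_\eps/r$ is a smooth function of $r^2$, equal to $1$ at $r=0$. So \eqref{rad} takes the form $x^2=r^2e^{\phi(r^2)}$ with $\phi$ smooth near $0$. By the inverse function theorem, $r^2$, $r/x$ and $f/x$ are smooth functions of $x^2$, and the last two are positive. In a chart with $x^2=h^m|w|^2$ we have
\begin{equation}\label{gw}
g_\eps=P^2h^m\Big|\frac fx\,\big(dw+w\,\partial\log h^m\big)+\frac rx\,w\,\tau\Big|^2+g_D+r^2b,
\end{equation}
which is smooth and positive definite at $w=0$.
\end{proof}

\subsection{Ricci curvature of the model metrics}
The main estimate is the following.

\begin{prop}\label{ric}
Suppose $Ric_g>0$. Then there are $a,c,\rho_0>0$ such that $Ric_{g_\eps}\ge c\,g_\eps$ on $\{\rho\le\rho_0\}$ for all $\eps>0$.
\end{prop}
\begin{proof}
By Lemma~\ref{nf}, the Ricci tensors of $g_0$ and $\Psi^*g$ differ by $O(\rho)$. Thus there are $c>0$ and $0<\rho_0<1$ with
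\begin{equation}\label{ric0}
Ric_{g_0}\ge 2c\,g_0\qquad\text{for }0<\rho\le\rho_0 .
\end{equation}
Below, $C$ and the $O$-symbols stand for constants independent of $a$ and $\eps$.

For each $\eps\ge0$ we use $r=r_\eps(x)$ as the radial coordinate, so that all the metrics $g_\eps$ live on $(0,\rho_0]\times S$. Write $\tau=\alpha+i\beta$. By \eqref{dr} and \eqref{ge}, $g_\eps=\check g+\varphi^2\vartheta^2$, where
\[
\check g=P^2(dr+r\alpha)^2+g_D+r^2b,\qquad \varphi=Pf,\qquad \vartheta=\Theta+\frac rf\,\beta .
\]
The metric $\check g$ does not depend on $f$. It is smooth on $[-\rho_0,\rho_0]\times\cD$ and invariant under $r\mapsto-r$. Hence the hypersurface $\{r=0\}$ is totally geodesic, and along it $\check\nabla r=\partial_r$ is a unit normal. We decrease $\rho_0$ so that $\|dr\|^2\ge\frac12$, and examine the terms of \eqref{kk}.

First we treat the Hessian of $\varphi$. Put
\[
Q=\check\nabla^2r+dr\otimes d\log P+d\log P\otimes dr .
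\]
Since $f'/f=(1-u)/r$, we have
\begin{equation}\label{hess}
-\varphi^{-1}\check\nabla^2\varphi=-\Big[P^{-1}\check\nabla^2P+\frac1r\,Q\Big]+K\,dr^2+\frac ur\,Q,
\end{equation}
and the bracket does not depend on $f$. The tensor $Q$ is smooth, and $Q(Y,Y)=0$ when $Y$ is tangent to the totally geodesic hypersurface $\{r=0\}$. Consequently
\begin{equation}\label{Q}
|Q(Y,Y)|\le C\,\|Y\|\,\big(|dr(Y)|+r\|Y\|\big).
\end{equation}

Next we treat $\Omega=\varphi\,d\vartheta$. From $f\,(r/f)'=u$ we get
\[
\Omega=P\,\big(f\,d\Theta+r\,d\beta+u\,dr\wedge\beta\big).
\]
The forms $d\Theta$ and $d\beta$ are pulled back from $\cD$, and $\check\nabla r=\partial_r+O(r)$. So their contractions with $\check\nabla r$ are $O(r)$. Together with \eqref{prof}, this gives
\begin{equation}\label{om1}
\Omega=O(r+u),\qquad \check\nabla r\lrcorner\,\Omega=O(r^2+u),
\end{equation}
and
\[
d^*\Omega=-P\,\check\nabla r\lrcorner\big(f'd\Theta+d\beta+u'\,dr\wedge\beta\big)+O(r+u)=O\Big(r+\frac ur\Big).
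\]
Since $\check\nabla\log\varphi=\check\nabla\log P+\frac{1-u}{r}\check\nabla r$, the third formula in \eqref{kk} yields
\begin{equation}\label{om2}
|Ric_{g_\eps}(e,Y)|\le C\Big(r+\frac ur\Big)\|Y\|.
\end{equation}
These estimates hold for $\eps=0$ too, with $u=0$.

Fix a point of $(0,\rho_0]\times\cD$, a tangent vector $Y$ there and $t\in\mathbb R$ with $\|Y\|^2+t^2=1$. Let $Z_\eps=Y+te$ be the corresponding unit vector of $g_\eps$, and put $\nu=\sqrt{dr(Y)^2+t^2}\le1$. When we subtract the formulas \eqref{kk} for $g_0$ from those for $g_\eps$, the tensor $Ric_{\check g}$ and the bracket in \eqref{hess} cancel. By \eqref{Q}, \eqref{om1}, \eqref{om2} and then \eqref{prof},
\[
\begin{split}
Ric_{g_\eps}(Z_\eps,Z_\eps)-Ric_{g_0}(Z_0,Z_0)
&\ge K\big(dr(Y)^2+\|dr\|^2t^2\big)-C\,\frac ur\,\nu-C(u+r)\\
&\ge u\Big(\frac{\nu^2}{4r^2}-C\,\frac\nu r\Big)-C(u+r)\\
&\ge-(C^2+C)\,\delta-Cr .
\end{split}
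\]
Choose $a$, and decrease $\rho_0$, so that the last expression is at least $-c$. Then \eqref{ric0} gives $Ric_{g_\eps}\ge c\,g_\eps$ for $0<r\le\rho_0$. By \eqref{dr} this region contains $\{0<\rho\le\rho_0\}$, and the inequality extends to the zero section by Lemma~\ref{smooth}.
\end{proof}

\begin{rmrk}\label{tors}
Suppose $p=0$, $\tau=0$ and $g_0$ is K\"ahler. The fundamental form of $g_\eps$ is $F_\eps=f_\eps\,dr\wedge\Theta+F_D+r^2F_b$, where $F_D$ and $F_b$ correspond to $g_D$ and $b$. Hence
\[
dF_\eps=(f_0-f_\eps)\,dr\wedge d\Theta .
\]
Thus the torsion created by opening the angle is proportional to the curvature of the normal bundle.
\end{rmrk}

\subsection{Proof of Theorem~\ref{open}}
From now on $a$ is fixed by Proposition~\ref{ric}, and constants may depend on it. The metric $g_\eps$ is compatible with $J_0$ rather than with $J$, so we replace it by
\[
\hat g_\eps=\tfrac12\big(g_\eps+g_\eps(J\cdot,J\cdot)\big).
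\]

\begin{lemma}\label{corr}
There are $C,\lambda_1>0$ with the following property. If $\eps>0$ and $\lambda=\max(\rho,\eps)\le\lambda_1$ at some point, then at that point
\[
\|Ric_{\hat g_\eps}-Ric_{g_\eps}\|_{g_\eps}\le C\lambda^{m-2}.
\]
\end{lemma}
\begin{proof}
Let $(w_0,y_0)$ be the point, and introduce new coordinates by $w=\lambda^m\tilde w$, $y=y_0+\lambda\tilde y$. We work on the set where $|\tilde y|\le1$ and
\[
\rho\le2\lambda\quad\text{if }\lambda=\eps,\qquad\qquad \lambda/2\le\rho\le2\lambda\quad\text{if }\lambda>\eps .
\]
Put $\eta=\eps/\lambda\in(0,1]$ and $\tilde x=x/\lambda^m=h^{m/2}|\tilde w|$, and let $\tilde r=r_\eta(\tilde x)$, $\tilde f=f_\eta(\tilde r)$. By \eqref{scal} and \eqref{gw},
\[
\lambda^{-2}g_\eps=P^2h^m\Big|\frac{\tilde f}{\tilde x}\big(d\tilde w+\tilde w\,\partial\log h^m\big)+\frac{\tilde r}{\tilde x}\,\tilde w\,\tau\Big|^2+\lambda^{-2}(g_D+r^2b).
\]
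In the first case $\eta=1$, so $\tilde f/\tilde x$ and $\tilde r/\tilde x$ are fixed positive smooth functions of $\tilde x^2$. In the second case $\tilde x\in[2^{-m},2^m]$, and on this interval they are positive and depend continuously on $\eta\in[0,1]$ in the $C^\infty$ topology. In both cases, for small $\lambda$, the metric $\lambda^{-2}g_\eps$ is uniformly equivalent to the Euclidean metric of the coordinates $(\tilde w,\tilde y)$, and its components are uniformly bounded in $C^2$.

A smooth function of $(w,y)$ vanishing to order $j$ on $\{w=0\}$ has $C^2$-norm $O(\lambda^{mj})$ in the new coordinates. The change of coordinates multiplies the components $dw(EY)$ by $\lambda^{1-m}$, and all other components of $E$ by factors at most $1$. By Lemma~\ref{cs}, $E$ therefore has $C^2$-norm $O(\lambda^m)$, and so does $\lambda^{-2}(\hat g_\eps-g_\eps)$. Hence the components of the two Ricci tensors in the new coordinates differ by $O(\lambda^m)$. Measured with $g_\eps$, the difference is $O(\lambda^{m-2})$.
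\end{proof}

We identify $g$ with $\Psi^*g$ near $D$. Fix a smooth function $\chi_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For small $\lambda_0>0$ put $\chi=\chi_0(\rho/\lambda_0)$ and
\[
G_\eps=\chi\, g+(1-\chi)\,\hat g_\eps .
\]
For $\eps>0$ this is a smooth Hermitian metric on $\cX'$, equal to $g$ outside $\{\rho<\lambda_0\}$.

On $\{\rho\le\lambda_0/2\}$ and for $0<\eps\le\lambda_0$, Proposition~\ref{ric} and Lemma~\ref{corr} give
\[
Ric_{G_\eps}\ge(c-C\lambda_0^{m-2})\,g_\eps ,
\]
which is positive if $\lambda_0$ is small.

It remains to consider the compact set $W=\{\lambda_0/2\le\rho\le\lambda_0\}$. As $g$ is $J$-Hermitian, $\hat g_0-g$ is the $J$-invariant part of $g_0-g$. In the coordinates $(z,y)$ we have $J=J_0+O_{m-1}$, so Lemma~\ref{nf} gives $\hat g_0-g=O_3$. Therefore $G_0-g$ has $C^2$-norm $O(\lambda_0)$ on $W$ in these coordinates, and $Ric_{G_0}>0$ on $W$ if $\lambda_0$ is small. Fix $\lambda_0$ meeting both requirements. Then $G_\eps\to G_0$ smoothly on $W$ as $\eps\to0$, so $Ric_{G_\eps}>0$ everywhere for small $\eps>0$.

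In the presence of a compact group we choose the auxiliary metric invariant. Then $\Psi$ is equivariant, the data in Lemma~\ref{nf} are invariant by uniqueness, and so is $G_\eps$. \qed

\subsection{Proof of Theorem~\ref{log} and Corollary~\ref{lcy}}
Lemma~\ref{fano} gives an invariant K\"ahler metric with $Ric>0$ on $(X,\sum(1-1/m_i)D_i)$. Theorem~\ref{open} does not require the metric to be K\"ahler, so it can be applied to $D_1,\dots,D_l$ in turn. After $l$ steps we have a smooth invariant Hermitian metric on $X$ with $Ric>0$. It agrees with the initial metric outside the given neighbourhood of $\bigcup D_i$. This proves Theorem~\ref{log}.

For the corollary put $M=4a_1\cdots a_l$ and $m_i=M/a_i\ge4$. Then
\[
-K_X-\sum\Big(1-\frac1{m_i}\Big)D_i=\Big(-K_X-\sum D_i\Big)+\frac1M\sum a_iD_i
\]
is the sum of a nef and an ample class, hence ample. \qed

\subsection{Proof of Theorem~\ref{toric}}
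We use standard facts on toric varieties from \cite{Ful}. The invariant prime divisors $D_i$ have simple normal crossings, and $-K_X\sim\sum D_i$. After passing to a multiple, the polytope of an invariant ample divisor has an interior lattice point. Translating this point to the origin gives an ample divisor $\sum a_iD_i$ with all $a_i>0$. Thus a) follows from Corollary~\ref{lcy}.

For b) we use Kleiman's iterated blow-ups \cite{Kle}. Let $S_0$ be a point, $S_1=X$, and $\pi_0:S_1\to S_0$ the constant map. Inductively, let $S_{k+1}$ be the blow-up of $S_k\times_{S_{k-1}}S_k$ along the diagonal, and let $\pi_k:S_{k+1}\to S_k$ be induced by the first projection. The diagonal is a section of that projection. Hence each $S_k$ is a projective manifold, $\pi_k$ is a submersion, and its fibre $X_s$ over $s\in S_k$ is the blow-up at $s$ of the fibre of $\pi_{k-1}$ through $s$. In particular, every manifold obtained from $X$ by $k$ successive point blow-ups is some $X_s$, $s\in S_k$.

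The torus $\mathbb T=(\mathbb C^*)^n$ acts on all the $S_k$, and the maps $\pi_k$ are equivariant. By Borel's fixed point theorem, the closure of the orbit $\mathbb T s$ contains a fixed point $s_0$. The fibre $X_{s_0}$ arises from $X$ by successively blowing up fixed points, so it is a projective toric manifold. By a) it has a Hermitian metric $g$ with $Ric>0$.

A smooth trivialization of $\pi_k$ near $s_0$ presents the nearby fibres as complex structures $J_{s'}$ on $X_{s_0}$, depending smoothly on $s'$. For $s'$ close to $s_0$, the $J_{s'}$-Hermitian metric $\frac12\big(g+g(J_{s'}\cdot,J_{s'}\cdot)\big)$ is $C^2$-close to $g$, so it has $Ric>0$. We may take $s'\in\mathbb T s$, and then $X_{s'}$ is biholomorphic to $X_s$. \qed

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{nonneg}}
A rational surface is an iterated blow-up of $\CP^2$ or of a Hirzebruch surface \cite{BHPV}, and these are toric. So it has a Hermitian metric with $Ric>0$ by Theorem~\ref{toric}. The K3 and Enriques surfaces have Ricci-flat K\"ahler metrics \cite{Yau}.

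Conversely, let $(X,g)$ be a compact Hermitian surface with $Ric\ge0$ and finite fundamental group. When $Ric>0$, the latter condition is automatic by Myers' theorem. According to Proposition~\ref{pluri} in the Appendix, there are two cases.

If $g$ is K\"ahler and scalar-flat, then it is Ricci-flat, and $X$ is a K3 or an Enriques surface. This cannot happen when $Ric>0$. Otherwise all plurigenera vanish. As $b_1=0$, the surface is then projective with irregularity zero, and it is rational by Castelnuovo's criterion \cite{BHPV}. \qed

\section{Examples}
In the following examples Theorem~\ref{log} applies with a single smooth divisor $D$. The resulting metrics are K\"ahler outside an arbitrarily thin tube around $D$.

\subsection{Surfaces}
\noindent$\bullet$ {\bf Hirzebruch surfaces.} On $\mathbb F_k$ let $D$ be the section with $D^2=-k$, and let $\Phi$ be a fibre. The class
\[
-K_X-\Big(1-\frac1m\Big)D=\Big(1+\frac1m\Big)D+(k+2)\Phi
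\]
has degree $1+1/m$ on $\Phi$ and $2-k/m$ on $D$. It is ample for $m>k/2$.

\medskip

\noindent$\bullet$ {\bf Collinear points.} Let $X$ be the blow-up of $\CP^2$ at $k$ distinct points of a line. Let $D$ be the proper transform of that line, and $H$ the pull-back of the hyperplane class. Then
\[
-K_X-\Big(1-\frac1m\Big)D=2H+\frac1mD .
\]
This class has degree $2-(k-1)/m$ on $D$ and positive degree on every other irreducible curve. By the Nakai criterion it is ample for $m>(k-1)/2$. Here $c_1^2=9-k$ is unbounded below.

\subsection{Higher dimensions}
\noindent$\bullet$ {\bf Blow-ups in codimension two.} Let $V$ be a smooth hypersurface in a projective manifold $Y$ with $-(K_Y+V)$ ample, and let $Z\subset V$ be any smooth divisor. Let $\pi:X\to Y$ be the blow-up along $Z$, with exceptional divisor $E_Z$, and let $D=\pi^*V-E_Z$ be the proper transform of $V$. Then
\[
-K_X-\Big(1-\frac1m\Big)D=-\pi^*(K_Y+V)+\frac1m\big(\pi^*V-E_Z\big)
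\]
is ample for large $m$, because $-E_Z$ is $\pi$-ample. So $X$ has a Hermitian metric with $Ric>0$.

This covers the blow-up of $\CP^3$ along any smooth curve lying on a smooth surface of degree at most three. It also covers the blow-up of a smooth cubic threefold along any smooth curve contained in a smooth hyperplane section.

\section{Appendix}
\subsection{Scalar curvature and plurigenera}
The next fact is due to Gauduchon \cite{G1,G2}. We recall the short argument for the reader's convenience.

\begin{prop}\label{pluri}
Let $(X,g)$ be a compact Hermitian surface with Riemannian scalar curvature $s\ge0$. Then either all plurigenera of $X$ vanish, or $g$ is K\"ahler and $s=0$.
\end{prop}
\begin{proof}
By \cite{G1} there is a conformal metric $\tilde g=v^2g$ whose Lee form $\tilde\theta$ is co-closed. Normalize its Chern scalar curvature $\tilde s^{\,C}$ to agree with the Riemannian one in the K\"ahler case. Then $\tilde s^{\,C}=\tilde s+\frac12\|\tilde\theta\|^2$ by \cite{G2}, and the conformal change formula gives
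\[
\int_X\tilde s^{\,C}\,dV_{\tilde g}=\int_X\big(6\|dv\|^2+sv^2\big)\,dV_g+\frac12\int_X\|\tilde\theta\|^2\,dV_{\tilde g}\ \ge\ 0 .
\]
If the integral vanishes, then $v$ is constant, $s=0$ and $\tilde\theta=0$, so $g$ is K\"ahler. Otherwise $K_X$ has negative degree with respect to $\tilde g$. A line bundle with a non-zero holomorphic section has non-negative degree, so all plurigenera vanish.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{BM} Ya. V. Bazaikin, I. V. Matvienko, On four-dimensional $T^2$-manifolds of positive Ricci curvature, Siberian Math. J. 48 (2007).

\bibitem{Bes} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BGN} C. P. Boyer, K. Galicki, M. Nakamaye, On positive Sasakian geometry, Geom. Dedicata 101 (2003), 93--102.

\bibitem{Bur} B. L. Burdick, Ricci-positive metrics on connected sums of projective spaces, Differential Geom. Appl. 62 (2019), 212--233.

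\bibitem{CDS} X. Chen, S. Donaldson, S. Sun, K\"ahler--Einstein metrics on Fano manifolds. I: Approximation of metrics with cone singularities, J. Amer. Math. Soc. 28 (2015), 183--197.

\bibitem{CLW} X. Chen, C. LeBrun, B. Weber, On conformally K\"ahler, Einstein manifolds, J. Amer. Math. Soc. 21 (2008), 1137--1168.

\bibitem{CG} D. Corro, F. Galaz-Garc\'ia, Positive Ricci curvature on simply-connected manifolds with cohomogeneity-two torus actions, Proc. Amer. Math. Soc. 148 (2020), 3087--3097.

\bibitem{Del} T. Delzant, Hamiltoniens p\'eriodiques et images convexes de l'application moment, Bull. Soc. Math. France 116 (1988), 315--339.

\bibitem{Fau} M. Faulk, On Yau's theorem for effective orbifolds, Expo. Math. 37 (2019), 382--409.

\bibitem{Ful} W. Fulton, \emph{Introduction to toric varieties}, Princeton University Press, 1993.

\bibitem{G1} P. Gauduchon, Le th\'eor\`eme de l'excentricit\'e nulle, C. R. Acad. Sci. Paris 285 (1977), 387--390.

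\bibitem{G2} P. Gauduchon, La 1-forme de torsion d'une vari\'et\'e hermitienne compacte, Math. Ann. 267 (1984), 495--518.

\bibitem{Kle} S. Kleiman, Multiple-point formulas I: Iteration, Acta Math. 147 (1981), 13--49.

\bibitem{Le} C. LeBrun, Einstein metrics on complex surfaces, in \emph{Geometry and physics (Aarhus, 1995)}, Dekker, 1997, 167--176.

\bibitem{Leg} E. Legendre, Toric K\"ahler--Einstein metrics and convex compact polytopes, J. Geom. Anal. 26 (2016), 399--427.

\bibitem{Nash} J. C. Nash, Positive Ricci curvature on fibre bundles, J. Differential Geom. 14 (1979), 241--254.

\bibitem{NNP} A. Nguyen, S. Ning, L. Pusey-Nazzaro, An almost K\"ahler Cheeger--Gromoll splitting theorem with applications, arXiv:2608.18477.

\bibitem{Per} G. Perelman, Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers, in \emph{Comparison geometry}, MSRI Publ. 30 (1997), 157--163.

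\bibitem{Rei} P. Reiser, Generalized surgery on Riemannian manifolds of positive Ricci curvature, Trans. Amer. Math. Soc. 376 (2023), 3397--3418.

\bibitem{SY} J.-P. Sha, D. Yang, Positive Ricci curvature on compact simply connected 4-manifolds, Proc. Sympos. Pure Math. 54, Part 3 (1993), 529--538.

\bibitem{Tian} G. Tian, On Calabi's conjecture for complex surfaces with positive first Chern class, Invent. Math. 101 (1990), 101--172.

\bibitem{Yang} X. Yang, Scalar curvature on compact complex manifolds, Trans. Amer. Math. Soc. 371 (2019), 2073--2087.

\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I, Comm. Pure Appl. Math. 31 (1978), 339--411.

\end{thebibliography}

\end{document}
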